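\documentclass{article}

\usepackage{amsmath, enumerate, a4wide}
\usepackage{amsfonts, amsthm}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{problem}{Problem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\spn}{\operatorname{span}}
\newcommand{\leak}{\operatorname{leak}}
\newcommand{\Ex}{\mathbb{E}}

\title{Rota's Basis Conjecture holds with $o(n)$ extra bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Rota's Basis Conjecture predicts that the elements of $n$ bases of a rank $n$ matroid can be regrouped into $n$ rainbow bases. We prove that such a regrouping exists in every matroid once the number of bases slightly exceeds the rank. For large $n$, any $n$ bases of a matroid of rank at most $n-n^{3/4}\log n$ can be decomposed into $n$ rainbow bases, with each element used exactly once. In rank $n$, we obtain a decomposition into $n$ bases which have $n-o(n)$ colours each, and we prove the conjecture whenever the given bases have $n^{3/4}\log n$ elements in common.
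\end{abstract}

\section{Introduction}
Rota's Basis Conjecture dates from 1989 (see \cite{HR}). Take $n$ bases $B_1,\dots,B_n$ of an $n$-dimensional vector space, give the vectors of $B_c$ colour $c$, and call a set \emph{rainbow} if no colour occurs in it twice. The conjecture says that the $n^2$ coloured vectors can be regrouped into $n$ rainbow bases.

The statement involves only the notion of independence, and it is usually posed for matroids. Recall that a \emph{matroid} consists of a finite ground set and a nonempty, downward closed family of \emph{independent} subsets, in which any independent set can be extended by an element of any larger one. The \emph{rank} of a set is the size of its largest independent subset, and its \emph{span} consists of the elements whose addition does not raise the rank. A \emph{basis} is an independent set spanning the ground set. Overlapping bases can be made disjoint by replacing shared elements with parallel copies, and this is how statements about overlapping bases should be read.
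\begin{conjecture}[Rota's Basis Conjecture]\label{Conjecture_Rota}
The union of $n$ disjoint bases of a rank $n$ matroid can be partitioned into $n$ rainbow bases.
\end{conjecture}

The known cases of the conjecture place strong assumptions on the matroid or on the bases. Wild~\cite{Wild} proved it for strongly base orderable matroids, and Geelen and Humphries~\cite{GH} for paving matroids. For vector spaces of characteristic zero it holds in dimensions $p\pm1$, where $p$ is an odd prime. This follows from work of Huang and Rota~\cite{HR}, Drisko~\cite{Drisko} and Glynn~\cite{Glynn} on the Alon--Tarsi Conjecture, and Ercan~\cite{Ercan} has recently taken the algebraic approach further. The conjecture also holds with high probability for random bases of vector spaces (Sauermann~\cite{Sauermann}) and for random spanning trees (K\"uhn~\cite{Kuhn}).

For arbitrary bases of arbitrary matroids, progress has followed the three directions listed by Pokrovskiy~\cite{Pokrovskiy}.
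\begin{enumerate}[(1)]
\item \textbf{Packing rainbow bases:} Buci\'c, Kwan, Pokrovskiy and Sudakov~\cite{BKPS} found $(1/2-o(1))n$ disjoint rainbow bases. Montgomery and Sauermann~\cite{MS} raised this to $(1-o(1))n$.
\item \textbf{Covering by rainbow independent sets:} Aharoni and Berger~\cite{AB} showed that $2n$ sets suffice, and Montgomery and Sauermann~\cite{MS} that $(1+o(1))n$ do. Algorithmic results in this direction are due to Arndt, Moseley, Pruhs, Swamy and Zlatin~\cite{AMPSZ}.
\item \textbf{Packing large rainbow independent sets:} Pokrovskiy~\cite{Pokrovskiy} found $n-o(n)$ disjoint rainbow independent sets of size $n-o(n)$. This was the first asymptotic form of the conjecture for all matroids.
\end{enumerate}
None of these results produces a partition into bases. Either some elements are left over, or some of the sets fail to span. Here we keep the whole conclusion of Conjecture~\ref{Conjecture_Rota}, and allow the number of bases to be slightly larger than the rank.

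\begin{theorem}\label{Theorem_main}
Let $n$ be sufficiently large, and let $B_1,\dots,B_n$ be disjoint bases of a matroid of rank at most $n-n^{3/4}\log n$. Then $B_1\cup\dots\cup B_n$ can be partitioned into $n$ rainbow bases.
\end{theorem}

This is a case of the conjecture itself, since an instance of rank $r<n$ becomes an instance of rank $n$ when the same $n-r$ new independent elements are added to every basis. In that language it reads as follows.

\begin{corollary}\label{Corollary_common}
For sufficiently large $n$, Rota's Basis Conjecture holds for any $n$ bases of a rank $n$ matroid which have at least $n^{3/4}\log n$ elements in common.
\end{corollary}

When the rank is $n$ and nothing more is assumed, the same proof gives a partition into bases which are all nearly rainbow.

\begin{theorem}\label{Theorem_square}
Let $n$ be sufficiently large, and let $B_1,\dots,B_n$ be disjoint bases of a rank $n$ matroid. Then $B_1\cup\dots\cup B_n$ can be partitioned into $n$ bases, in each of which no colour occurs more than twice and at most $\lceil n^{3/4}\log n\rceil$ colours occur twice.
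\end{theorem}

These statements contain the asymptotic results in (2) and (3). For (2), add $\lceil 2n^{3/4}\log n\rceil$ further bases to a rank $n$ instance, apply Theorem~\ref{Theorem_main}, and delete the added elements. For (3), delete one element of each repeated colour in Theorem~\ref{Theorem_square}. Conjecture~\ref{Conjecture_Rota} in full remains open.

For general matroids, we know of no earlier version of Theorem~\ref{Theorem_main} even with a number of bases linear in the rank. For vector spaces of characteristic zero, Glynn's determinant congruence~\cite{Glynn} gives its conclusion in rank $r$ whenever some prime $p$ satisfies $r\le p-1\le n$ (compare \cite[Theorem C]{Ercan}). The closest result that we know about exact partitions in all matroids is due to Akrami, Liu, Raj and V\'egh~\cite{ALRV}. They showed that a partition into bases can be chosen to split one given set evenly, or two given sets almost evenly. Theorem~\ref{Theorem_main} splits $n$ sets evenly at once, and relies on these sets being bases. For arbitrary colour classes, deciding whether there is a partition into rainbow bases is intractable~\cite{BS,HKK}.

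\section{Proof outline}\label{Section_outline}
This section sets up the notation for the whole paper and describes the argument. Throughout, $B_1,\dots,B_n$ are disjoint bases of a matroid of rank $r$, where $1\le r\le n$, and $E=B_1\cup\dots\cup B_n$. A \emph{decomposition} is a partition of $E$ into bases $C_1,\dots,C_n$. The indices of the sets $B_c$ are \emph{colours}, and the indices of the sets $C_j$ are \emph{columns}. We treat colours and columns as two disjoint sets of $n$ \emph{vertices}. A \emph{cell} is a pair $cj$ consisting of a colour and a column.

A \emph{graph} always means a bipartite multigraph between the colours and the columns. We write $G(q)$ for the number of edges of $G$ in the cell $q$, and we add, subtract and compare graphs cell by cell. A cell also stands for the graph with one edge, lying in that cell. We say that $G$ is \emph{$4$-bounded} if $G(q)\le4$ for all $q$, and that $q$ is \emph{missing} from $G$ if $G(q)=0$. We often use K\H{o}nig's Theorem, which says that a $d$-regular graph is a sum of $d$ perfect matchings.

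\begin{definition}[Patterns and feasible graphs]
The \emph{pattern} of a decomposition is the $r$-regular graph $A$ with $A(cj)=|B_c\cap C_j|$. A graph $Y$ is \emph{feasible} if $Y\ge A$ for the pattern $A$ of some decomposition.
\end{definition}

All three results of the introduction follow from the next theorem.
\begin{theorem}\label{Theorem_general}
Let $n$ be sufficiently large. Let $K$ be a regular graph of degree at least $r+n^{3/4}\log n$, with $1\le K(q)\le 4$ for every cell $q$. Then $K$ is feasible.
\end{theorem}

The proof starts from a larger feasible graph and removes edges from it. So we have a partition into bases at every stage, and it is the colours that are gradually corrected. Elements are moved between the bases by the usual exchanges from the theory of matroid partition~\cite{Edmonds}.

Fix a decomposition. For $y\in E$, let $c(y)$ and $j(y)$ be the colour and column of $y$, and call $c(y)j(y)$ the \emph{cell of $y$}. Write $y\to z$ if $y\notin\spn(C_{j(z)}-z)$. Thus
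$$C_j(y):=\{z\in C_j: y\to z\}$$
is the unique minimal subset of $C_j$ spanning $y$. If $y\in C_j$ then $C_j(y)=\{y\}$. Otherwise $C_j(y)+y$ is a circuit, and $y$ can replace any element of $C_j(y)$ in $C_j$.

\begin{definition}[Walks]
A \emph{walk} is a sequence $y_0\to y_1\to\dots\to y_s$ with $s\ge0$. The \emph{label} of a step $y\to z$ is the cell $c(y)j(z)$. A walk \emph{fits in} a graph $Q$ if each cell $q$ is the label of at most $Q(q)$ of its steps.
\end{definition}

The label of $y\to z$ is the cell that $y$ would occupy after replacing $z$. Moving the elements around a closed walk through $x$ takes $x$ out of its cell, and the labels record the room that this requires (Lemma~\ref{Lemma_switching}).

For $S\subseteq B_c$, the set $\bigcup_{y\in S}C_j(y)$ spans $S$, so it has at least $|S|$ elements. By Hall's Theorem we can therefore fix, for each cell $q=cj$, a bijection
\begin{equation}\label{Eq_bijection}
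\phi_q:B_c\to C_j\qquad\text{with } y\to\phi_q(y)\text{ for all }y\in B_c
\end{equation}
(this is Brualdi's exchange property~\cite{Brualdi}). For an edge $e$ in the cell $q$ we put $\phi_e=\phi_q$.

Suppose that $Y$ is regular and that $A\le Y$ is a pattern. Then the spare room $Y-A$ is also regular. For any perfect matching in $Y-A$, the bijections (\ref{Eq_bijection}) combine into a permutation of $E$. So every element lies on a closed walk whose labels are all cells with spare room. The difficulty is that this walk may be very long, and may use a cell many times when there is room to use it only once. We deal with this in four steps. In them, $G$ is a regular graph of spare room, of degree roughly $n^{3/4}$.
\begin{itemize}
\item Let $Z$ be the set of elements that can be reached from a given set by walks fitting in a suitable random subgraph of $G$. We show that $Z$ is almost closed under all steps with labels in $G$ (Lemma~\ref{Lemma_leak}). This is the main estimate, and it needs no expansion of $G$.
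\item It follows that most elements lie on a non-constant closed walk fitting in $G$. So most edges of $Y$ can be deleted, one at a time, without losing feasibility (Lemma~\ref{Lemma_most}).
\item It also follows that a \emph{prescribed} element can be taken out of its cell, provided that $G$ has no small cut between two particular sets of vertices (Lemma~\ref{Lemma_rerouting}).
\item Using the second step, we rearrange the spare room until it has no such cut (Lemma~\ref{Lemma_linking}). Hence any one edge of $Y$ can be deleted (Lemma~\ref{Lemma_deletion}), and Theorem~\ref{Theorem_general} follows quickly.
\end{itemize}
Counting elements that can be moved by long sequences of exchanges is central to \cite{BKPS,Pokrovskiy,MS}. The idea of studying reachability by rainbow walks inside a random set of labels comes from work on rainbow cycles, see Tomon~\cite{Tomon} and Alon, Buci\'c, Sauermann, Zakharov and Zamir~\cite{ABSZZ}. We analyse it with the Margulis--Russo formula~\cite{Russo} and a standard expander decomposition, both of which are included below.

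\section{Proof of Theorem~\ref{Theorem_main}}
Logarithms are natural unless a base is shown. Fix
$$m=\left\lfloor \tfrac15 n^{3/4}\log n\right\rfloor,\qquad \Delta=\frac{n^2\log^3 n}{m},\qquad t=\frac{200\,n^2\Delta}{m^2}.$$
Then $\Delta=\Theta(n^{5/4}\log^2n)$ and $t=\Theta(n^{7/4})$. In particular
\begin{equation}\label{Eq_parameters}
m=o(n),\qquad n=o(\Delta),\qquad \Delta=o(m^2),\qquad t=o(mn).
\end{equation}
All implied constants are absolute, and $n$ is assumed to be sufficiently large.

We begin with the standard fact that exchanges along a shortest closed walk can be made simultaneously.

\begin{lemma}[Switching lemma]\label{Lemma_switching}
Fix a decomposition with pattern $A$, and let $x$ be an element with cell $q$. If some non-constant closed walk through $x$ fits in a graph $Q$, then $A+Q-q$ is feasible.
\end{lemma}
\begin{proof}
Take a shortest such walk $x=y_0\to\dots\to y_s=x$. Then $s\ge2$ and $y_0,\dots,y_{s-1}$ are distinct, so $y_{i-1}\notin C_{j(y_i)}$ for every $i$. If $1\le i<l\le s$ and $j(y_i)=j(y_l)=j$, then $y_l\notin C_j(y_{i-1})$. Otherwise the step $y_{i-1}\to y_l$, which has the same label as $y_{i-1}\to y_i$, would give a shorter non-constant closed walk through $x$ fitting in $Q$.

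For each column $j$, go through the indices $i\in\{1,\dots,s\}$ with $j(y_i)=j$ in decreasing order, and replace $y_i$ by $y_{i-1}$ in $C_j$. When $i$ is reached, no element of the original set $C_j(y_{i-1})$ has been removed. So the circuit that $y_{i-1}$ forms with the current basis still contains $y_i$, and the replacement gives a basis. In the end we have a new decomposition. Its pattern is obtained from $A$ by adding the labels of the walk and subtracting the cells of $y_1,\dots,y_s$. It is therefore at most $A+Q-q$.
\end{proof}

We now measure how far a reachable set is from being closed. Parallel edges of a graph $G$ are treated as different edges, and a set $Q$ of edges of $G$ is also viewed as a graph.

\begin{definition}[Leak]
Fix a decomposition, an $m$-regular graph $G$ and a set $X\subseteq E$. For a set $Q$ of edges of $G$, let $Z_X(Q)$ be the set of last elements of walks which start in $X$ and fit in $Q$. For an edge $e$ of $G$ in the cell $cj$, put
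$$\leak_X(e,Q)=\big|B_c\cap \big(Z_X(Q)\setminus Z_X(Q\setminus\{e\})\big)\big|+\big|C_j\cap \big(Z_X(Q\cup\{e\})\setminus Z_X(Q)\big)\big|.$$
Let $L_X(Q)$ be the sum of $\leak_X(e,Q)$ over all edges $e$ of $G$.
\end{definition}

The set $Z_X(Q)$ grows with $Q$. Appending one step to a walk shows that, for an edge $e$ in the cell $cj$,
\begin{equation}\label{Eq_append}
y\in B_c\cap Z_X(Q\setminus\{e\})\quad\Longrightarrow\quad C_j(y)\subseteq Z_X(Q\cup\{e\}).
\end{equation}
In sums over edges we write $e=cj$ to mean that $e$ lies in the cell $cj$.

\begin{lemma}[Consequences of a small leak]\label{Lemma_closed}
In this setting, let $Z=Z_X(Q)$ and $L=L_X(Q)$. Then the following hold.
\begin{enumerate}[(i)]
\item There are at most $L$ pairs $(e,y)$ such that $e=cj$ is an edge of $G$, $y\in B_c\setminus Z$ and $\phi_e(y)\in Z$.
\item $\sum_{e=cj}\big||Z\cap B_c|-|Z\cap C_j|\big|\le 2L$, where the sum is over all edges of $G$.
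\item For all but at most $2L$ edges $e=cj$ of $G$, we have $\spn(Z\cap B_c)=\spn(Z\cap C_j)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $e=cj$, let $\mathrm{out}(e)$ count the $y\in B_c\cap Z$ with $\phi_e(y)\notin Z$, and let $\mathrm{in}(e)$ count the $y\in B_c\setminus Z$ with $\phi_e(y)\in Z$. If $y$ is counted by $\mathrm{out}(e)$, then by (\ref{Eq_append}) either $y\in Z\setminus Z_X(Q\setminus\{e\})$ or $\phi_e(y)\in Z_X(Q\cup\{e\})\setminus Z$. Hence $\mathrm{out}(e)\le\leak_X(e,Q)$. Since $\phi_e$ is a bijection,
$$|Z\cap B_c|-|Z\cap C_j|=\mathrm{out}(e)-\mathrm{in}(e).$$
As $G$ is $m$-regular, the left side sums to $m|Z|-m|Z|=0$. So $\sum_e\mathrm{in}(e)=\sum_e\mathrm{out}(e)\le L$, which gives (i) and (ii).

All but at most $2L$ edges have $\leak_X(e,Q)=\mathrm{in}(e)=0$. For such an edge, (\ref{Eq_append}) shows that $Z\cap C_j$ spans $Z\cap B_c$. These two independent sets have the same size, so their spans are equal. This proves (iii).
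\end{proof}

The next lemma is a standard decomposition into expanders, in the form that we need.

\begin{lemma}[Clusters]\label{Lemma_clusters}
Let $G$ be a $4$-bounded $m$-regular graph, and let $\lambda=64\log n$. The vertices can be partitioned into $O(n\log^2 n/m)$ sets, called \emph{clusters}, with the following property. If $h$ is an integer-valued function on the vertices and $H_W$ is the lower median of $h$ on the cluster $W$, then
$$\sum_W\sum_{v\in W}|h(v)-H_W|\le\frac1{4\lambda}\sum_{e=cj}|h(c)-h(j)|.$$
\end{lemma}
\begin{proof}
Start with a single part. As long as some part $W$ has a nonempty subset $U$ with $|U|\le|W|/2$ and with fewer than $4\lambda|U|$ edges to $W\setminus U$, split $W$ into $U$ and $W\setminus U$. Charge the edges between the two new parts equally to the vertices of $U$. Each vertex is charged at most $\log_2(2n)$ times, so in the end there are $O(n\log^2n)$ edges between different parts.

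A vertex in a part of size less than $m/8$ sends at least $m/2$ edges to other parts. Hence there are $O(n\log^2n/m)$ such vertices. There are at most $16n/m$ larger parts, so the number of parts is as claimed.

Within a final part $W$, consider the sets $\{v\in W:h(v)\ge i\}$ for integers $i>H_W$, and the sets $\{v\in W:h(v)\le i\}$ for integers $i<H_W$. Each such set $U$ has $|U|\le|W|/2$, and so sends at least $4\lambda|U|$ edges to $W\setminus U$. A vertex $v$ lies in $|h(v)-H_W|$ of these sets, and an edge $cj$ inside $W$ leaves $|h(c)-h(j)|$ of them. Summing proves the inequality.
\end{proof}

We come to the main estimate. The leak only involves the effect of each edge on its own colour and its own column. To exploit this we give every vertex its own random sampling rate, so that the expected leak is bounded by a sum of partial derivatives. By Lemmas~\ref{Lemma_closed}(ii) and~\ref{Lemma_clusters}, the functions being differentiated nearly agree on each cluster. Their derivatives then combine into a single derivative per cluster.

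\begin{lemma}[Leak lemma]\label{Lemma_leak}
Fix a decomposition and a $4$-bounded $m$-regular graph $G$. There is a random pair $(Q_1,Q_2)$ of disjoint sets of edges of $G$ such that:
\begin{enumerate}[(i)]
\item $\mathbb P(e\in Q_1\text{ and }e'\in Q_2)\ge1/16$ for any two distinct edges $e,e'$ of $G$.
\item $\Ex\, L_X(Q_1)\le\Delta$ and $\Ex\, L_X(Q_2)\le\Delta$ for every $X\subseteq E$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $\lambda$ and the clusters from Lemma~\ref{Lemma_clusters}, and let $W(v)$ be the cluster containing $v$. Put $b=1/32$, so that $\exp(-\lambda b)=n^{-2}$. Choose the following random variables independently:
\begin{itemize}
\item for each vertex $v$, a number $\alpha_v\in[-b,b]$ with density $\rho(a)=\dfrac{\lambda\exp(-\lambda|a|)}{2(1-n^{-2})}$;
\item for each cluster $W$, a uniform number $\beta_W\in[-b,b]$;
\item for each edge $e$, a uniform number $u_e\in[0,1]$.
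\end{itemize}
For $e=cj$ let
$$p_e=\tfrac38+\alpha_c+\alpha_j+\beta_{W(c)}+\beta_{W(j)}\in\left[\tfrac14,\tfrac12\right].$$
Put $Q_1=\{e:u_e<p_e\}$ and $Q_2=\{e:u_e>1-p_e\}$. These sets are disjoint, have the same distribution, and satisfy (i). It remains to prove (ii) for $Q_1$ and a fixed set $X$.

For a function $f$ on sets of edges, let $\overline f=\Ex[f(Q_1)\mid\alpha,\beta]$. This is a multilinear polynomial in the numbers $p_e$. Conditioning on whether $e\in Q_1$ gives the Margulis--Russo formula
$$\frac{\partial\overline f}{\partial p_e}=\Ex\big[f(Q_1\cup\{e\})-f(Q_1\setminus\{e\})\mid\alpha,\beta\big].$$
Viewing $\overline f$ as a function of $\alpha$ and $\beta$, the chain rule gives
\begin{equation}\label{Eq_chain}
\frac{\partial\overline f}{\partial\alpha_v}=\sum_{e\ni v}\frac{\partial\overline f}{\partial p_e},\qquad\qquad
\frac{\partial\overline f}{\partial\beta_W}=\sum_{v\in W}\frac{\partial\overline f}{\partial\alpha_v}.
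\end{equation}
Define $h_c(Q)=|Z_X(Q)\cap B_c|$ for colours and $h_j(Q)=|Z_X(Q)\cap C_j|$ for columns. These functions are increasing, so $\leak_X(e,Q)\le\sum_{v\in e}\big(h_v(Q\cup\{e\})-h_v(Q\setminus\{e\})\big)$. Therefore
\begin{equation}\label{Eq_derivatives}
\Ex\,L_X(Q_1)\le\sum_v\Ex\,\frac{\partial\overline{h_v}}{\partial\alpha_v}.
\end{equation}
Let $H_W(Q)\in[0,n]$ be the lower median of the numbers $h_v(Q)$ with $v\in W$, and write $h_v=H_{W(v)}+g_v$. By Lemma~\ref{Lemma_clusters} and Lemma~\ref{Lemma_closed}(ii), every $Q$ satisfies
\begin{equation}\label{Eq_deviation}
\sum_v|g_v(Q)|\le\frac{L_X(Q)}{2\lambda}.
\end{equation}

We bound the contributions of $H$ and $g$ to (\ref{Eq_derivatives}) separately. For a cluster $W$, use (\ref{Eq_chain}) and integrate over $\beta_W$ first. Since $0\le\overline{H_W}\le n$, we get
$$\sum_{v\in W}\Ex\,\frac{\partial\overline{H_W}}{\partial\alpha_v}=\Ex\,\frac{\partial\overline{H_W}}{\partial\beta_W}\le\frac n{2b}=16n.$$
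For a vertex $v$, integrate over $\alpha_v$ first. For any polynomial $\psi$, integration by parts gives
$$\int_{-b}^b\psi'(a)\rho(a)\,da=\rho(b)\big(\psi(b)-\psi(-b)\big)+\lambda\int_{-b}^b\operatorname{sign}(a)\psi(a)\rho(a)\,da.$$
We have $\rho(b)\le\lambda/n^2$, $|\overline{g_v}|\le n$ and $\Ex|\overline{g_v}|\le\Ex|g_v(Q_1)|$. Hence
$$\Ex\,\frac{\partial\overline{g_v}}{\partial\alpha_v}\le\frac{2\lambda}n+\lambda\,\Ex|g_v(Q_1)|.$$
Sum these bounds over the $O(n\log^2n/m)$ clusters and the $2n$ vertices. With (\ref{Eq_derivatives}) and (\ref{Eq_deviation}), this gives
$$\Ex\,L_X(Q_1)\le O\!\left(\frac{n^2\log^2n}{m}\right)+4\lambda+\frac12\,\Ex\,L_X(Q_1).$$
Thus $\Ex\,L_X(Q_1)=O(n^2\log^2n/m)$, which is at most $\Delta$.
\end{proof}

We use the leak lemma twice. The first application shows that two elements which can replace a common third element can usually reach each other, and so lie on a closed walk.

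\begin{lemma}[Most edges can be deleted]\label{Lemma_most}
Let $Y$ be a $4$-bounded regular graph of degree at least $r+2m$. Let $D$ be a graph with at most $m$ edges such that $Y-D$ is feasible. Then $Y-D-q$ is feasible for all but at most $t$ of the cells $q$ with $(Y-D)(q)>0$.
\end{lemma}
\begin{proof}
Fix a decomposition with pattern $A\le Y-D$. The graph $Y-A$ splits into at least $2m$ perfect matchings, and at most $m$ of them are needed to contain $D$. So there is an $m$-regular graph $G\le Y-A-D$.

Call an element \emph{stuck} if it lies on no non-constant closed walk fitting in $G$. Suppose that $(Y-D)(q)>0$ and that $Y-D-q$ is not feasible. Then $A(q)>0$, and by Lemma~\ref{Lemma_switching} every element with cell $q$ is stuck. It is therefore enough to show that at most $t$ elements are stuck.

A \emph{fork} is a quadruple $(x,e,x',e')$ in which $x,x'$ are elements of different colours, $e=c(x)j$ and $e'=c(x')j$ are edges of $G$ at the same column $j$, and $\phi_e(x)=\phi_{e'}(x')$. Given $x$, there are $m$ choices for $e$, then at least $m-4$ choices for $e'$, and then exactly one for $x'$. Take $(Q_1,Q_2)$ from Lemma~\ref{Lemma_leak}. Call a fork \emph{active} if $e\in Q_1$ and $e'\in Q_2$. An active fork is \emph{bad} if $x'\notin Z_{\{x\}}(Q_1)$ or $x\notin Z_{\{x'\}}(Q_2)$.

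If an active fork is not bad, then the walks from $x$ to $x'$ and back form a non-constant closed walk fitting in $Q_1+Q_2\le G$. So every active fork whose first element is stuck is bad. By Lemma~\ref{Lemma_leak}(i), each stuck element contributes at least $m(m-4)/16$ to the expected number of bad forks.

Now fix $x$, and consider the active forks $(x,e,x',e')$ with $x'\notin Z_{\{x\}}(Q_1)$. Since $e\in Q_1$, we have $\phi_{e'}(x')=\phi_e(x)\in Z_{\{x\}}(Q_1)$. By Lemma~\ref{Lemma_closed}(i) there are at most $L_{\{x\}}(Q_1)$ possibilities for $(e',x')$, and each leaves at most $4$ possibilities for $e$. In the same way, for fixed $x'$ there are at most $4L_{\{x'\}}(Q_2)$ active forks with $x\notin Z_{\{x'\}}(Q_2)$. As $|E|\le n^2$, Lemma~\ref{Lemma_leak}(ii) bounds the expected number of bad forks by $8n^2\Delta$. Hence the number of stuck elements is at most $128n^2\Delta/(m(m-4))\le t$.
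\end{proof}

The second application moves a prescribed element. It needs the following connectivity condition.

\begin{definition}[Linking]
Let $J$ be a set of columns and $R$ a set of colours. A graph $G$ \emph{links} $J$ to $R$ if, for every set of vertices $S$ with $J\subseteq S$ and $R\cap S=\emptyset$, more than $2\Delta$ edges of $G$ have exactly one end in $S$.
\end{definition}

\begin{lemma}[Rerouting lemma]\label{Lemma_rerouting}
Let $A$ be the pattern of a decomposition, and let $ck$ be a cell with $A(ck)>0$. Let $G$ be a $4$-bounded $m$-regular graph which links $J$ to $R$, where $J$ and $R$ are nonempty and $k\notin J$. Then there are $j\in J$ and $d\in R$ such that
$$A+G+cj+dk-ck$$
is feasible.
\end{lemma}
\begin{proof}
Choose $x\in B_c\cap C_k$, and let $X=\bigcup_{j\in J}C_j(x)$. By Lemma~\ref{Lemma_leak} there is a set $Q$ of edges of $G$ with $L_X(Q)\le\Delta$. Put $Z=Z_X(Q)$. Let $S$ consist of the colours $d$ with $x\in\spn(Z\cap B_d)$ and the columns $j$ with $x\in\spn(Z\cap C_j)$.

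Since $X\subseteq Z$, we have $J\subseteq S$. By Lemma~\ref{Lemma_closed}(iii), at most $2\Delta$ edges of $G$ have exactly one end in $S$. As $G$ links $J$ to $R$, there is a colour $d\in R\cap S$. Now $Z\cap B_d$ spans $x$ and $C_k-x$ does not. So some $y\in Z\cap B_d$ lies outside $\spn(C_k-x)$, which means that $y\to x$.

Take a walk from some $y_0\in X$ to $y$ which fits in $Q$. Let $j=j(y_0)\in J$, and note that $y_0\ne x$ because $k\notin J$. Then $x\to y_0\to\dots\to y\to x$ is a non-constant closed walk fitting in $G+cj+dk$, and Lemma~\ref{Lemma_switching} applies.
\end{proof}

The rest of the proof of Theorem~\ref{Theorem_general} uses the matroid only through Lemmas~\ref{Lemma_most} and~\ref{Lemma_rerouting}. We will twice use the following consequence of counting degrees.
\begin{equation}\label{Eq_dense}
\begin{minipage}{0.82\textwidth}
An $m$-regular graph has at least $mn/3>2\Delta$ edges between any set of at least $2n/3$ colours and any set of at least $2n/3$ columns.
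\end{minipage}
\end{equation}
First we find a feasible graph to start from.

\begin{lemma}[Starting graph]\label{Lemma_start}
The graph with $4$ edges in every cell is feasible.
\end{lemma}
\begin{proof}
Decompositions exist, since $B_1,\dots,B_n$ is one. Choose a pattern $A$ minimizing $\sum_q\max(0,A(q)-4)$, and suppose that $A(ck)\ge5$ for some cell $ck$. Call a cell $q$ \emph{light} if $A(q)\le2$. Each vertex lies in at least $n-r/3\ge2n/3$ light cells. By Hall's Theorem, a simple bipartite graph with parts of size $n$ and minimum degree at least $n/2$ has a perfect matching. Applying this $m$ times gives a simple $m$-regular graph $G$ made of light cells.

Let $J=\{j:cj\text{ is light}\}$ and $R=\{d:dk\text{ is light}\}$. Then $k\notin J$, and $G$ links $J$ to $R$ by (\ref{Eq_dense}). Lemma~\ref{Lemma_rerouting} gives a pattern $A'\le A+G+cj+dk-ck$, where $cj$ and $dk$ are distinct light cells. We have $A'\le4$ on light cells, $A'\le A$ on all other cells, and $A'(ck)<A(ck)$. This contradicts the choice of $A$.
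\end{proof}

When there is little spare room, it need not link the sets that we want. The next lemma rearranges it so that it does. The only operation used is to replace two edges $cj',c'j$ of the spare room by $cj,c'j'$, which keeps it regular.

\begin{lemma}[Linking lemma]\label{Lemma_linking}
Let $Y$ be a feasible $4$-bounded regular graph of degree at least $r+3m$, in which each vertex lies in at most $2m$ missing cells. Let $J$ be a set of columns and $R$ a set of colours, both of size between $m/4$ and $m$. Then there is an $m$-regular graph $G$ which links $J$ to $R$ and for which $Y-G$ is feasible.
\end{lemma}
\begin{proof}
Let $\ell=\lceil24\Delta/n\rceil$, so that $\ell=o(m)$. Call a graph $F$ \emph{admissible} if each of its edges has exactly one end in $J\cup R$, the vertices in $J\cup R$ have degree at most $m/2$, and all other vertices have degree at most $\ell$. Such a graph has at most $2\ell n=o(m^2)$ edges.

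Consider the pairs $(G,F)$ in which $G$ is $m$-regular, $Y-G$ is feasible, and $F\le G$ is admissible. By K\H{o}nig's Theorem there is such a pair with $F$ empty. Choose one in which $F$ has as many edges as possible. Call a vertex outside $J\cup R$ \emph{full} if it has degree $\ell$ in $F$.

\begin{claim}\label{Claim_full}
At least $3n/4$ colours are full, and at least $3n/4$ columns are full.
\end{claim}

To deduce the lemma, suppose that $J\subseteq S$, that $R\cap S=\emptyset$, and that at most $2\Delta$ edges of $G$ have exactly one end in $S$. A full colour sends $\ell$ edges of $F$ to $J$, so at most $2\Delta/\ell\le n/12$ full colours lie outside $S$. Thus $S$ contains at least $2n/3$ colours. Likewise at least $2n/3$ columns lie outside $S$. This contradicts (\ref{Eq_dense}), so $G$ links $J$ to $R$.

\begin{proof}[Proof of Claim~\ref{Claim_full}]
We prove the statement about colours. The other statement is proved by interchanging colours with columns and $R$ with $J$, since Lemma~\ref{Lemma_most} treats the two sides alike.

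Suppose that fewer than $3n/4$ colours are full. Then the set $R'$ of colours outside $R$ which are not full has size at least $n/5$. Since $F$ has $o(m^2)$ edges, the set $J'$ of columns in $J$ with degree at most $m/2-1$ in $F$ has size at least $m/5$. For every cell $q\in R'\times J'$, the graph $F+q$ is admissible.

Put $Y'=Y-G$. This is a feasible $4$-bounded regular graph of degree at least $r+2m$. In the rest of this proof ``missing'' means missing from $Y'$, so each vertex lies in at most $3m$ missing cells. Define the \emph{box} of a cell $cj$ to be the set of cells $c'j'$ such that $G-F$ has an edge in each of $c'j$ and $cj'$. The graph $G-F$ is $4$-bounded, and its degrees are between $m/2$ and $m$. So every box has at least $m^2/64$ cells, and every cell lies in the boxes of at most $m^2$ cells.

Fix a column $j$. Choosing $c'$, $j'$ and $c$ in this order shows that there are at most $m\cdot3m\cdot m$ pairs $(cj,c'j')$ in which $c'j'$ is a missing cell in the box of $cj$. So at most $768m$ cells at $j$ have $m^2/256$ or more missing cells in their box. Let $T$ be the set of cells $q\in R'\times J'$ such that $q$ is not missing, $G(q)=0$, and the box of $q$ has fewer than $m^2/256$ missing cells. Then
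$$|T|\ge\frac m5\left(\frac n5-772m\right)\ge\frac{mn}{30}.$$

We now choose distinct cells $q_1,q_2,\ldots\in T$. Let $U_s$ be the set of non-missing cells in the boxes of $q_1,\dots,q_s$. Starting from $s=0$, we maintain that
\begin{equation}\label{Eq_greedy}
Y'-q_1-\dots-q_s\text{ is feasible}\qquad\text{and}\qquad|U_s|\ge sm^2/128,
\end{equation}
and we stop as soon as $|U_s|>t+m$.

Suppose that we have not stopped. Then $s\le128(t+m)/m^2\le m-1$ by (\ref{Eq_parameters}). Discard from $T$ the cells $q_1,\dots,q_s$. Then discard the cells $q$ for which $Y'-q_1-\dots-q_s-q$ is not feasible. By Lemma~\ref{Lemma_most} there are at most $t$ of these. Finally discard the cells whose box contains at least $m^2/256$ cells of $U_s$. There are at most $256|U_s|$ of these. In total we have discarded $O(t+m)=o(mn)$ cells, so some cell $q_{s+1}\in T$ remains. Its box contains at least $m^2/64-2m^2/256=m^2/128$ non-missing cells outside $U_s$, so (\ref{Eq_greedy}) holds for $s+1$.

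The process therefore stops with $s\le m$ and $|U_s|>t+m$. By Lemma~\ref{Lemma_most} there is a cell $c'j'\in U_s\setminus\{q_1,\dots,q_s\}$ such that $Y'-q_1-\dots-q_s-c'j'$ is feasible. Let $cj$ be one of $q_1,\dots,q_s$ whose box contains $c'j'$. Then $Y'-cj-c'j'$ is feasible. Since $G(cj)=0$, we have $c'\ne c$ and $j'\ne j$. So $cj'$ and $c'j$ are distinct cells, and each contains an edge of $G-F$. The graph
$$G^*=G-cj'-c'j+cj+c'j'$$
is $m$-regular and contains the admissible graph $F+cj$. Moreover $Y-G^*\ge Y'-cj-c'j'$, so $Y-G^*$ is feasible. This contradicts the choice of $(G,F)$.
\end{proof}
This completes the proof of Lemma~\ref{Lemma_linking}.
\end{proof}

Together, Lemmas~\ref{Lemma_rerouting} and~\ref{Lemma_linking} allow any prescribed edge to be deleted.

\begin{lemma}[Deletion lemma]\label{Lemma_deletion}
Let $Y$ be a feasible $4$-bounded regular graph of degree at least $r+4m$, in which each vertex lies in at most $m$ missing cells. Then $Y-q$ is feasible for every cell $q$ with $Y(q)>0$.
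\end{lemma}
\begin{proof}
Write $q=ck$. By K\H{o}nig's Theorem there is an $m$-regular graph $G_0$ such that $Y-G_0$ is feasible. If $G_0(q)>0$ we are done, so assume that $G_0(q)=0$. Let $J$ and $R$ be the neighbourhoods of $c$ and $k$ in $G_0$. Both have size between $m/4$ and $m$, and $k\notin J$.

Apply Lemma~\ref{Lemma_linking} to $Y-G_0$. This gives an $m$-regular graph $G$ linking $J$ to $R$, and a pattern $A\le Y-G_0-G$. The graph $G$ is $4$-bounded because $G\le Y$. If $A(q)=0$, then $A\le Y-q$ and we are done. Otherwise Lemma~\ref{Lemma_rerouting} shows that $A+G+cj+dk-q$ is feasible for some $j\in J$ and $d\in R$. The cells $cj$ and $dk$ are distinct, so $cj+dk\le G_0$. Hence this feasible graph is at most $Y-q$.
\end{proof}

A graph stops being regular when an edge is deleted, so the deletion lemma cannot simply be repeated. Instead we use it to delete one perfect matching at a time.

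\begin{proof}[Proof of Theorem~\ref{Theorem_general}]
The degree of $K$ is at least $r+5m$. By Lemma~\ref{Lemma_start} there is a feasible $4$-bounded regular graph $Y\ge K$. Choose one of smallest degree, and suppose that $Y\ne K$. Then the regular graph $Y-K$ contains a perfect matching $P$, and $Y-P$ is not feasible.

Since $Y$ is feasible and regular of degree greater than $r$, there is a perfect matching $P'$ such that $Y_1=Y-P'$ is feasible. Choose $P'$ to share as many cells with $P$ as possible. Let $cj$ be a cell of $P$ which is not in $P'$, and let $cj'$ and $c'j$ be the cells of $P'$ at $c$ and at $j$. Neither $cj$ nor $c'j'$ is in $P'$, and no cell is missing from $Y$. So $Y_1$ has an edge in each of these two cells.

We show that $Y_1-cj-c'j'$ is feasible. By Lemma~\ref{Lemma_deletion} there is a pattern $A\le Y_1-cj$. The regular graph $Y_1-A$ has a perfect matching $P_1$ containing $cj$, and then $Y_1-P_1$ is feasible. If $c'j'$ is in $P_1$, this already gives what we want. Otherwise we apply Lemma~\ref{Lemma_deletion} to $Y_1-P_1$ and the cell $c'j'$. This is allowed, because $Y_1-P_1$ is regular of degree at least $r+4m$ and has at most two missing cells at each vertex.

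Now $P''=P'-cj'-c'j+cj+c'j'$ is a perfect matching, and $Y-P''\ge Y_1-cj-c'j'$ is feasible. The matching $P$ contains $cj$, and so contains neither $cj'$ nor $c'j$. Thus $P''$ shares more cells with $P$ than $P'$ does, which is a contradiction. Hence $Y=K$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{Theorem_main} and~\ref{Theorem_square}]
Let $K_{n,n}$ be the graph with one edge in every cell. Theorem~\ref{Theorem_main} is the case $K=K_{n,n}$ of Theorem~\ref{Theorem_general} (rank zero being trivial). For Theorem~\ref{Theorem_square}, take $r=n$ and let $K$ be the sum of $K_{n,n}$ and any simple $\lceil n^{3/4}\log n\rceil$-regular graph.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Corollary_common}]
Let $M$ be the matroid and let $I=B_1\cap\dots\cap B_n$. The sets $B_c\setminus I$ are bases of the contraction $M/I$, which has rank $n-|I|$. By Theorem~\ref{Theorem_main}, their elements can be regrouped into rainbow bases $C_1,\dots,C_n$ of $M/I$. The cells $cj$ for which $C_j$ has no element of colour $c$ form an $|I|$-regular graph. Split it into perfect matchings $P_x$ indexed by $x\in I$. For each $x\in I$ and each cell $cj$ of $P_x$, add the colour $c$ copy of $x$ to $C_j$. Each $C_j$ receives one copy of every element of $I$, and so becomes a rainbow basis of $M$. Each copy is used exactly once.
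\end{proof}

\section{Concluding remarks}
The exponent $3/4$ comes from Claim~\ref{Claim_full}. There the number of exceptional cells in Lemma~\ref{Lemma_most}, which is about $n^4/m^3$, has to be smaller than $mn$. We have no reason to think that this is the limit of the method. Some spare room is essential to it, however, since elements move only into cells which have room for them. Removing the last extra basis would prove Conjecture~\ref{Conjecture_Rota} for large $n$, and appears to need a further idea. The following problem lies in between.
\begin{problem}
Show that there is a constant $C$ such that any $n$ disjoint bases of a matroid of rank at most $n-C$ can be decomposed into $n$ rainbow bases.
\end{problem}

In Theorem~\ref{Theorem_square} the repeated colours can be confined to any prescribed simple regular graph of degree $\lceil n^{3/4}\log n\rceil$. Confining them to a few of the bases instead would give a common strengthening of the packing theorem of \cite{MS} and of the exact partitions studied here.
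\begin{problem}
Show that any $n$ disjoint bases of a rank $n$ matroid can be decomposed into $n$ bases of which $n-o(n)$ are rainbow.
\end{problem}

Finally, the assumption that the colour classes are bases gave us the bijections (\ref{Eq_bijection}), on which the whole argument rests. The conclusion of Theorem~\ref{Theorem_main} makes sense without that assumption.
\begin{problem}
Fix $\epsilon>0$ and let $n$ be large. Suppose that a union of $n$ disjoint bases is coloured so that each colour is used at most $(1-\epsilon)n$ times. Must it have a partition into $n$ rainbow bases?
\end{problem}

\end{document}
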